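\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}\def\cM{{\mathcal M}}\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}\def\cZ{{\mathcal Z}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ev}{ev}
\def\op{{\rm op}}\def\OP{{\rm OP}}

\title[Regularity or orientability]{Spectral characterization of manifolds
from either regularity or orientability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
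We prove that Connes' five conditions on a commutative spectral triple, with no
strengthening, force the algebra to be that of smooth functions on a compact
manifold. In fact four are enough: one may omit regularity, or one may omit
orientability. The second choice characterizes all compact manifolds, orientable
or not. An example with singular spectrum shows that one cannot omit both.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cA$ be a commutative unital involutive algebra of bounded operators on a
Hilbert space $\cH$, and let $D$ be a self-adjoint operator in $\cH$. Write $X$ for
the spectrum of the norm closure of $\cA$, and $\cH_\infty=\bigcap_m\Dom D^m$. In
\cite{Co96} Connes asked whether the following conditions, in which $p\geq1$ is
an integer, imply that $X$ is a manifold and $\cA=C^\infty(X)$.

\begin{enumerate}
\item \emph{Dimension.} The singular values of $(D+i)^{-1}$ satisfy
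$\mu_k=O(k^{-1/p})$.
\item \emph{Order one.} $[[D,a],b]=0$ for all $a,b\in\cA$.
\item \emph{Regularity.} $\cA$ and $[D,\cA]$ are contained in
$\bigcap_m\Dom\delta^m$, where $\delta=[|D|,\cdot\,]$.
\item \emph{Orientability.} For some Hochschild cycle
$c=\sum a^0\otimes\dots\otimes a^p$, the operator
$\pi_D(c)=\sum a^0[D,a^1]\cdots[D,a^p]$ is $1$ if $p$ is odd, and is a self-adjoint
unitary anticommuting with $D$ if $p$ is even.
\item \emph{Finiteness and absolute continuity.} $\cH_\infty$ is an $\cA$-module
of the form $e\cA^n$, with $e=e^*=e^2\in M_n(\cA)$, and
\begin{equation}\label{ac}
\langle\xi,\eta\rangle=\int_X(\xi|\eta)\,d\lambda,\qquad
(\xi|\eta)=\sum\xi_k^*\eta_k ,
\end{equation}
where $\lambda$ is the measure $f\mapsto\Tr_\omega(f|D|^{-p})$ given by a fixed
Dixmier trace.
\end{enumerate}
We denote by (5$'$) the weaker form of (5) in which $\lambda$ is allowed to be any
finite positive Radon measure. It makes no reference to $p$.

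After an attempt by Rennie and V\'arilly \cite{RV}, Connes
\cite[Theorem 1.1]{Co13} gave a positive answer under two further hypotheses: the
cycle $c$ is antisymmetric, and \emph{every} endomorphism of the module
$\cH_\infty$ is regular (strong regularity). He also showed that the second one can
be traded for a multiplicity assumption \cite[Theorem 1.2]{Co13}. He left open, in
\cite[\S\S12.4, 12.5]{Co13}, whether antisymmetry is needed, whether (1)--(5) alone
make $X$ smooth, and what happens when regularity is weakened. \'Ca\'ci\'c
\cite[Corollary 2.19]{Ca} relaxed the algebraic relations required of $\pi_D(c)$,
keeping both further hypotheses. To our knowledge this is the most general
result so far. We prove the following.

\begin{thm}\label{main}
Suppose that $(\cA,\cH,D)$ satisfies {\rm(1)}, {\rm(2)}, {\rm(5)} and at least one
of {\rm(3)}, {\rm(4)}. Then $X$ is a compact smooth $p$-dimensional manifold without
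boundary, and $\cA=C^\infty(X)$. Moreover $\cH_\infty=C^\infty(X,S)$ for a smooth
hermitian bundle $S$, the measure $\lambda$ is a smooth positive density, and $D$
is an elliptic differential operator of order one. If {\rm(4)} holds, $X$ is
oriented.
\end{thm}

In the regular case neither the integer $p$ nor the Dixmier trace is needed.

\begin{thm}\label{mainreg}
Suppose only {\rm(2)}, {\rm(3)} and {\rm(5$'$)}. Then the conclusions of Theorem
\ref{main} hold, except that the dimensions of the components of $X$ are not
prescribed. At each $x\in X$ the symbol of $D$ is an orthogonal direct sum of
Clifford multiplications, for finitely many Euclidean metrics on $T_x^*X$.
\end{thm}

It is natural to ask whether (1), (2) and (5) already suffice. They do not.

\begin{thm}\label{counter}
There is a triple satisfying {\rm(1)}, {\rm(2)} and {\rm(5)}, with $p=10$, for which
$X$ is not a topological manifold.
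\end{thm}

As in \cite{Co13}, the candidates for charts are maps $a:X\to\R^r$ with components in
$\cA$, on which the derivations contained in $[D,\cdot\,]$ have maximal rank. There
are three things to prove.
\begin{enumerate}
\item[a)] The map $a$ is open, and is a smooth chart wherever it is injective.
\item[b)] Under orientability, $a$ is locally injective.
\item[c)] Under regularity, $a$ is locally injective.
\end{enumerate}
Point a) is obtained in \S\ref{charts} by integration by parts, the device used by
Malliavin \cite{Ma} to prove smoothness of densities. It requires no flows. For
b) we observe in \S\ref{anti} that antisymmetry is automatic. In \S\ref{flows} we
then exponentiate the derivations by a product formula in the manner of Trotter
\cite{Tr}, which replaces the use of strong regularity in \cite[\S6]{Co13}. For c) we
restrict the heat kernel to a fibre of $a$, and find in \S\ref{heat} that the fibre
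is locally a single point. The commutator computation there is related to
Higson's method for continuing zeta functions \cite{Hi}. In \S\ref{transport} we
carry this information to the neighbouring fibres. Voiculescu's theorem, on
which local injectivity rests in \cite{Co13}, is not used.

Theorems \ref{main} and \ref{mainreg} are proved in \S\ref{recon}, and Theorem
\ref{counter} in \S\ref{example}. After some final remarks, an appendix gives the
commutator estimates needed for c).

\section{Preliminaries}\label{prelim}

Conditions (2) and (5$'$) are assumed everywhere except in \S\S\ref{example} and
\ref{final}. Inner products are antilinear in the first variable. We put
$\Lambda=(1+D^2)^{1/2}$ and let $\cH_s$, $s\in\R$, be the Hilbert scale with norms
$\|w\|_s=\|\Lambda^sw\|$.

Let $S=e\,\C^n$ be the continuous vector bundle on $X$ defined by $e$. By
\eqref{ac}, $\cH=L^2(X,\lambda,S)$. Since $C(X)$ acts faithfully, $\lambda$ has full
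support and no fibre $S_x$ is zero. If $\eta_1,\dots,\eta_n$ are the columns of $e$,
every $w\in\cH_\infty$ equals $\sum w_k\eta_k$ with $w_k=(\eta_k|w)$. An
\emph{endomorphism} is an $\cA$-linear map of $\cH_\infty$, that is, an element of
$eM_n(\cA)e$. It is bounded on $\cH$, hence continuous on $\cH_\infty$ by the closed
graph theorem. By (2),
\[
\sigma(f)=i[D,f]
\]
is an endomorphism, self-adjoint when $f$ is real.

The next lemma is a version of \cite[Propositions 2.3, 2.4]{Co13} and of the
functional calculus of \cite{RV} which does not use regularity.

\begin{lem}\label{basic}
{\rm(a)} For some $s_0>0$, the space $\cH_{s_0}$ embeds continuously in $C(X,S)$.
The operator $\Lambda^{-1}$ is compact.

{\rm(b)} The seminorms $\|f\eta_k\|_s$ make $\cA$ a Fr\'echet algebra in which bounded
sets are relatively compact, and the identification $\cH_\infty=e\cA^n$ is
topological.

{\rm(c)} If $a=(a_1,\dots,a_r)$ are real elements of $\cA$, then $G\mapsto G(a)$ maps
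$C^\infty(\R^r)$ continuously into $\cA$.
\end{lem}

\proof (a) The inclusion $\cH_\infty\to C(X,S)$ has closed graph because $\lambda$
has full support. So $\sup|w|\leq C\|w\|_{s_0}$ for some $s_0$. It follows that
$\sum_k|(\Lambda^{-s_0}u_k)(x)|^2\leq C'$ for every orthonormal family $(u_k)$.
Integrating over $X$, we see that $\Lambda^{-s_0}$ is Hilbert--Schmidt.

(b) The element $\tau=\sum(\eta_k|\eta_k)$ is the rank of $S$. It takes finitely many
values, all nonzero, so it is invertible in $\cA$. The map $f\mapsto(f\eta_k)_k$ from
$\cA$ to $\cH_\infty^n$ has the left inverse
$(w^k)_k\mapsto\tau^{-1}\sum(\eta_k|w^k)$. Its image is thus the range of an idempotent
matrix of endomorphisms, and is closed. Bounded sets of $\cH_\infty$ are relatively
compact by (a). The product is separately, hence jointly, continuous. The maps
$w\mapsto w_k$ are continuous since each $w\mapsto w_k\eta_l$ is an endomorphism.

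(c) For a polynomial $G$, condition (2) gives
$[D,G(a)]=\sum(\partial_jG)(a)[D,a_j]$. By induction,
\begin{equation}\label{chain}
D^k(G(a)w)=\sum_{|\alpha|\leq k}(\partial^\alpha G)(a)\,w_{k,\alpha},
\end{equation}
with $w_{k,\alpha}\in\cH_\infty$ independent of $G$. Now approximate a smooth $G$,
with all its derivatives, by polynomials.
\endproof

Thus $\cA$ contains cutoff functions and partitions of unity, and an element which
does not vanish at $x$ can be inverted near $x$. Continuous derivations obey the
chain rule. Derivations of $\cA$ do not increase supports, and neither do operators
whose commutators with $\cA$ are endomorphisms. Strictly positive elements have
real square roots. Hence every $*$-character of $\cA$ is bounded, and is the
evaluation $\ev_x$ at some $x\in X$.

\begin{defn}
A \emph{vector field} is a $*$-derivation $\theta$ of $\cA$ for which there is
$\dv\theta\in\cA$ with
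\[
\int\theta f\,d\lambda=-\int f\,\dv\theta\,d\lambda\qquad\forall f\in\cA .
\]
We let $T_x$ be the real vector space of the functionals $\ev_x\circ\,\theta$, where
$\theta$ is a vector field.
\end{defn}

Vector fields are closed under brackets and under multiplication by real elements
of $\cA$. They have formal adjoints, so they are continuous by the closed graph
theorem. For $\xi\in\cH_\infty$ the derivation
\[
\theta_\xi f=(\xi|\sigma(f)\xi)
\]
is a vector field, because
$\int\theta_\xi f\,d\lambda=i\int f\,\big((D\xi|\xi)-(\xi|D\xi)\big)\,d\lambda$.
Polarize the matrix entries $(\eta_k|\sigma(f)\eta_l)$, as in
\cite[Lemma 4.3]{Co13}. This gives finitely many fields $\theta_j$ of the form
$\theta_\xi$, and endomorphisms $\gamma_j$, such that
\begin{equation}\label{formD}
\sigma(f)=\sum_j\theta_j(f)\gamma_j,\qquad
Dw=-i\sum_j\gamma_j\,e\,\theta_j(w)+\sum_kw_kD\eta_k .
\end{equation}
Here $\theta_j$ acts on $w\in\cA^n$ componentwise. We fix these $\theta_j$ from now on.

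\section{Integration by parts and local charts}\label{charts}

A family $a=(a_1,\dots,a_r)$ of real elements of $\cA$, possibly empty, is
\emph{free at $x$} if the map $T_x\to\R^r$, $\ell\mapsto(\ell(a_j))_j$, is onto. A free
family can be enlarged if $r<\dim T_x$. If $a$ is free at $x$, then by inverting a
Jacobian matrix we find an open set $O\ni x$ and vector fields $\partial_i$ with
\begin{equation}\label{dual}
\partial_ia_j=\delta_{ij}\quad\text{on }O .
\end{equation}
We write $\cA_c(O)$ for the elements of $\cA$ with support in $O$.

\begin{lem}\label{fibre}
Assume \eqref{dual}.

{\rm(a)} For $f\in\cA_c(O)$, the image of the measure $f\lambda$ under $a$ has a
density $\rho_f\in C_c^\infty(\R^r)$.

{\rm(b)} For each $y\in\R^r$ there is a positive Radon measure $\lambda_y$ on $O$ with
$\rho_f(y)=\int f\,d\lambda_y$. Its support is exactly $O\cap a^{-1}(y)$.

{\rm(c)} The map $a:O\to\R^r$ is open.
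\end{lem}

\proof For $G\in C^\infty(\R^r)$ we have
\[
\int\frac{\partial G}{\partial y_i}(a)\,f\,d\lambda
=-\int G(a)\,(\partial_if+f\dv\partial_i)\,d\lambda .
\]
By iteration, all distributional derivatives of the image of $f\lambda$ are finite
measures. This proves (a), with
$\partial\rho_f/\partial y_i=\rho_{\partial_if+f\dv\partial_i}$. The functional
$f\mapsto\rho_f(y)$ is positive, so it is a measure $\lambda_y$. Since $\rho_f$ is
supported in $a(\supp f)$, this measure is carried by $a^{-1}(y)$.

Let $f\in\cA_c(O)$ satisfy $f\geq0$ and $f(x')=1$. We claim that
$\rho_f(a(x'))>0$. The masses $\lambda_y(\supp f)$ are bounded in $y$, by (a) applied to a
cutoff function. So H\"older's inequality gives, for $k\geq2$,
\[
|\operatorname{grad}\rho_{f^k}|\leq Ck\,\rho_{f^{k-1}}\leq C'k\,(\rho_{f^k})^{1-1/k},
\]
with constants independent of $k$. The functions $u_k=(\rho_{f^k})^{1/k}$ are therefore
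$C'$-Lipschitz. If $B$ is a ball centred at $a(x')$, then
\[
\liminf_k\,\sup_Bu_k\geq\lim_k\Big(\frac1{|B|}\int_{a^{-1}(B)}f^k\,d\lambda\Big)^{1/k}\geq1 ,
\]
because $\lambda$ has full support. Taking $B$ small, we get $u_k(a(x'))>0$ for large
$k$, and the claim follows. It completes the proof of (b). It also shows that
$a(\supp f)$ is a neighbourhood of $a(x')$, which gives (c).
\endproof

\begin{lem}\label{criterion}
Suppose that for every $x\in X$ some family is free at $x$ and injective near $x$.
Then $X$ is a compact smooth manifold without boundary, $\cA=C^\infty(X)$,
$\cH_\infty=C^\infty(X,S)$, $\lambda$ is a smooth positive density, and $D$ is a
differential operator of order one.
\end{lem}

\proof Shrink $O$ so that $a$ is a homeomorphism of $O$ onto an open set of $\R^r$. Then
$\lambda_y$ is the Dirac mass at $a^{-1}(y)$ times a number $\varrho(y)>0$, and
$\rho_f=\varrho\cdot(f\circ a^{-1})$. Using cutoff functions, we see that $\varrho$ is
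smooth, and then that $f\circ a^{-1}$ is smooth for every $f\in\cA$. So these charts
are compatible and $\cA\subset C^\infty(X)$. The opposite inclusion follows from
Lemma \ref{basic}(c) and a partition of unity. The $\theta_j$ are now derivations of
$C^\infty(X)$, and \eqref{formD} describes $D$.
\endproof

\begin{lem}\label{rank}
If {\rm(1)} holds, then $\dim T_x\leq p$ for all $x$.
\end{lem}

\proof Let $a$ be free at $x$, with $r$ members. Take $w\in\cH_\infty$ supported in $O$
with $w(x)\neq0$, and a ball $B$ around $a(x)$ on which $\rho_{(w|w)}$ is bounded below
by a positive constant. For $G\in C_c^\infty(B)$ we have
$\|G(a)w\|\geq c\|G\|_{L^2}$, and $\|D(G(a)w)\|\leq C\|G\|_{H^1}$. By the min-max
principle, $|D|$ has at least $c'R^r$ eigenvalues below $R$, for large $R$. Hence
$r\leq p$.
\endproof

\section{The antisymmetry condition}\label{anti}

For a chain $c=\sum a^0\otimes\dots\otimes a^p$ and derivations $\vartheta_1,\dots,\vartheta_p$
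of $\cA$, put
$c(\vartheta_1,\dots,\vartheta_p)=\sum a^0\,\vartheta_1(a^1)\cdots\vartheta_p(a^p)\in\cA$.
Let $Pc$ be the antisymmetrization of $c$ in its last $p$ entries.

\begin{lem}\label{antisym}
If $c$ is a Hochschild cycle, then
\[
c(\vartheta_1,\dots,\vartheta_p)=\frac1{p!}\sum a^0\det\big(\vartheta_k(a^l)\big)_{k,l},
\qquad \pi_D(c)=\pi_D(Pc).
\]
\end{lem}

\proof The first formula is an instance of the graded commutativity of the cup
product \cite{Ge}. To check it, fix $k<p$ and consider the cochain
\[
\psi(a^0,\dots,a^{p-1})=a^0\,\vartheta_1(a^1)\cdots
(\vartheta_k\vartheta_{k+1})(a^k)\;\vartheta_{k+2}(a^{k+1})\cdots\vartheta_p(a^{p-1}).
\]
If $\vartheta_k\vartheta_{k+1}$ were a derivation, the terms of $\psi(bc)$ would cancel, $b$
being the Hochschild boundary. Its failure to be one, on a product $ff'$, is
$\vartheta_kf\,\vartheta_{k+1}f'+\vartheta_{k+1}f\,\vartheta_kf'$. Hence
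\[
0=(-1)^k\psi(bc)=c(\dots,\vartheta_k,\vartheta_{k+1},\dots)
+c(\dots,\vartheta_{k+1},\vartheta_k,\dots).
\]
So $c(\vartheta_1,\dots,\vartheta_p)$ is alternating, which is the first formula. The second
follows from it, since by \eqref{formD}
\begin{equation}\label{piD}
\pi_D(c)=(-i)^p\sum c(\theta_{j_1},\dots,\theta_{j_p})\,\gamma_{j_1}\cdots\gamma_{j_p}.
\end{equation}
\endproof

\begin{cor}\label{span}
Assume {\rm(1)} and {\rm(4)}. Then $\dim T_x=p$ for all $x$, and every vector field is
a combination of the $\theta_j$ with real coefficients in $\cA$.
\end{cor}

\proof Since $\pi_D(c)$ is invertible, some coefficient in \eqref{piD} is nonzero at
$x$. By Lemma \ref{antisym} and multilinearity, $\det(\theta_{j_k}a_l)(x)\neq0$ for some
real $a_1,\dots,a_p$. So \eqref{dual} holds with fields $\partial_i$ which are
combinations of the $\theta_j$. By Lemma \ref{rank} the $\partial_i$ give a basis of
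$T_{x'}$ for every $x'\in O$. Thus any vector field $\theta$ agrees on $O$ with
$\sum\theta(a_i)\partial_i$. Conclude with a partition of unity.
\endproof

\section{Flows and local injectivity in the orientable case}\label{flows}

In this section we assume (1) and (4), but not (3). By Corollary \ref{span},
\begin{equation}\label{invol}
[\theta_i,\theta_j]=\sum_kc_{ij}^k\theta_k,\qquad c_{ij}^k\in\cA\ \text{real}.
\end{equation}
For $u\in\cA^{n+1}$ put $|u|_k^2=\sum_{|I|\leq k}\|\theta_Iu\|^2_{L^2(\lambda)}$, where
$\theta_I$ runs over the words in the $\theta_j$. These norms are continuous, and by
\eqref{formD} they define the topology of $\cA^{n+1}$.

\begin{prop}\label{expo}
Each $\theta_\xi$ generates a one-parameter group $\alpha_t$ of $*$-automorphisms of
$\cA$. This group is equicontinuous for bounded $t$ and has smooth orbits.
\end{prop}

\proof After scaling we may assume $(\xi|\xi)\leq\frac12$. Then
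$\zeta=\big(\xi,\sqrt{1-(\xi|\xi)}\big)\in\cA^{n+1}$ satisfies $(\zeta|\zeta)=1$, and
$J=2\zeta\zeta^*-1$ is a self-adjoint unitary in $M_{n+1}(\cA)$. Let $\tilde D$ be the
operator on $\cA^{n+1}$ equal to $D$ on $e\cA^n$ and to $0$ on the orthogonal
complement. Put
\[
A_1=i\tilde D,\qquad A_2=iJ\tilde DJ,\qquad A_3=-2i(\xi|D\xi),\qquad A=A_1+A_2+A_3 .
\]
Each $A_l$ generates a group on $\cA^{n+1}$ with differentiable orbits, by the
spectral theorem for $l=1,2$ and by Lemma \ref{basic}(c) for $l=3$. Each has the form
$\sum M_j\theta_j+M_0$, with $M_j\in M_{n+1}(\cA)$, and $A_l+A_l^*$ is bounded in $L^2$.
By \eqref{invol}, $[\theta_I,A_l]$ is a combination of words of length at most $|I|$, with
coefficients in $M_{n+1}(\cA)$. Differentiating $|e^{tA_l}u|_k^2$ therefore gives
\begin{equation}\label{energy}
|e^{tA_l}u|_k\leq e^{C_k|t|}\,|u|_k .
\end{equation}

Let $u_\epsilon(t)$ be the curve starting at $u$ which follows the groups of
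$A_1,A_2,A_3,A_1,\dots$ in turn, each for a time $\epsilon$. The norms in
\eqref{energy} do not depend on $l$, so $|u_\epsilon(t)|_k\leq e^{C_k|t|}|u|_k$. On bounded
intervals these curves are thus bounded and equi-Lipschitz in every norm. By Lemma
\ref{basic}(b) and Ascoli's theorem, a subsequence converges locally uniformly as
$\epsilon\to0$. Passing to the limit in the integral equation shows that the limit
solves $\dot u=\frac13Au$. It obeys the same bounds.

The operator $A$ commutes with $J$, hence with $\zeta\zeta^*$, and
\[
A(f\zeta)=2i\,(\xi|D(f\xi))\,\zeta-2i(\xi|D\xi)f\zeta=2(\theta_\xi f)\,\zeta .
\]
So $f_t=(\zeta|u(3t/2))$ solves $\dot f_t=\theta_\xi f_t$, and $f_0$ is arbitrary.
Solutions are unique by Gronwall's lemma, since
$\frac d{dt}\int|f_t|^2d\lambda=-\int|f_t|^2\dv\theta_\xi\,d\lambda$. Uniqueness shows that
the maps $\alpha_t:f_0\mapsto f_t$ form a group of $*$-automorphisms. The bounds above give
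equicontinuity, and the equation gives smoothness.
\endproof

Let $\alpha_t$ be the group of $\theta_i$, and write $\alpha_tf=f\circ\Phi_t$. We need the
usual invariance of an involutive distribution (compare \cite{Su}):
\begin{equation}\label{invar}
\{\ell\circ\alpha_t\,:\,\ell\in T_x\}=T_{\Phi_t(x)} .
\end{equation}
Indeed, the functionals $\ell_j(t)=\ev_x\alpha_t\theta_j\alpha_{-t}$ solve the linear system
$\dot\ell_j=\sum_kc_{ij}^k(\Phi_tx)\ell_k$. Their span is therefore constant and equal to
$T_x$, while $\ell_j(t)\circ\alpha_t=\ev_{\Phi_t(x)}\theta_j$.

\begin{prop}\label{injor}
For every $x\in X$ some family of $p$ elements is free at $x$ and injective near $x$.
\end{prop}

\proof Renumber the $\theta_j$ and choose $a$ so that $\det(\theta_ka_l)_{k,l\leq p}$ does
not vanish at $x$. Let $\alpha^k$ be the group of $\theta_k$. As in \cite[\S3]{Co13}, define a
continuous map $h:\R^p\to X$ by
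\[
\ev_{h(t)}=\ev_x\circ\,\alpha^1_{t_1}\circ\dots\circ\alpha^p_{t_p}.
\]
For $f\in\cA$ the function $f\circ h$ is smooth, and $a\circ h$ is a local diffeomorphism
at $0$. So $\kappa=h\circ(a\circ h)^{-1}$ is a continuous map from a ball $B$ around $a(x)$ to
$O$, with $a\circ\kappa=\mathrm{id}$ and $\kappa(a(x))=x$. We must show that $\kappa(B)$ is a
neighbourhood of $x$.

By \eqref{invar}, the functional $f\mapsto\partial(f\circ\kappa)/\partial y_i$, taken at $y$,
lies in $T_{\kappa(y)}$. Testing it on the $a_j$ shows that it is
$\ev_{\kappa(y)}\partial_i$. By \eqref{formD} there is then a differential operator $L$ on $B$,
with smooth matrix coefficients, such that $(Dw)\circ\kappa=L(w\circ\kappa)$ for all
$w\in\cH_\infty$. For $\varphi\in C_c^\infty(B,\C^n)$, define $q_\varphi\in\cH_{-s_0}$ by
\[
\langle q_\varphi,w\rangle=\int_B\langle\varphi(y),w(\kappa(y))\rangle\,dy .
\]
Then $Dq_\varphi=q_{L^*\varphi}$. Thus $D^kq_\varphi\in\cH_{-s_0}$ for all $k$, which means that
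$q_\varphi\in\cH_\infty$. In particular $q_\varphi$ is a continuous section. It vanishes outside
the compact set $\kappa(\supp\varphi)$.

Replacing $w$ by $G(a)w$ in the definition gives
$\rho_{(q_\varphi|w)}(y)=\langle\varphi(y),w(\kappa(y))\rangle$. Choose $\varphi$ and $w$ so that this
is nonzero at $y=a(x)$. Then $q_\varphi$ is nonzero at some point of the fibre over $a(x)$,
and that point can only be $x$. So $\{q_\varphi\neq0\}$ is a neighbourhood of $x$ contained
in $\kappa(B)$.
\endproof

\section{The heat kernel along a fibre}\label{heat}

In this section and the next we assume (3), but neither (1) nor (4).

Let $\op^m$ be the space of operators on $\cH_\infty$ which are bounded from $\cH_{s+m}$ to
$\cH_s$ for all $s\in\R$. Let $\OP^m$ consist of the $T$ with $\delta^k(T)\in\op^m$ for all
$k\geq0$, and put $\nabla T=[D^2,T]=2\delta(T)|D|+\delta^2(T)$. Regularity implies that $\cA$ and
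$[D,\cA]$ lie in $\OP^0$ \cite[Appendix B]{CM}. Clearly
$\OP^m\OP^{m'}\subset\OP^{m+m'}$ and $\nabla\OP^m\subset\OP^{m+1}$.

Let $\cD$ be the algebra generated by $\cA$ and $D$. We filter it by
\[
\cD^m=\cD\cap\bigcap_{\epsilon>0}\op^{m+\epsilon},\qquad m\in\Z .
\]
The next lemma is proved in the appendix.

\begin{lem}\label{calc}
One has $\nabla\cD^m\subset\cD^{m+1}$ and $[\cA,\cD^m]\subset\cD^{m-1}$. The elements of $\cD^0$
are endomorphisms.
\end{lem}

Let $\cS^l$ be the set of $A\in\cD^l$ such that $[A,\cD^m]\subset\cD^{l+m-1}$ for all $m$. The
Leibniz and Jacobi identities give $\cS^l\cS^{l'}\subset\cS^{l+l'}$ and
$[\cS^l,\cS^{l'}]\subset\cS^{l+l'-1}$. By Lemma \ref{calc}, $\cA\subset\cS^0$ and $D^2\in\cS^2$. Hence
$\nabla a\in\cS^1$ and
\[
g(a,b):=\tfrac12\big(\sigma(a)\sigma(b)+\sigma(b)\sigma(a)\big)=-\tfrac12[\nabla a,b]\in\cS^0 .
\]
Let $\cZ\subset\cS^0\cap\OP^0$ be the algebra generated by $\cA$ and the $g(a,b)$.

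An element of $\cD^{-1}$ is an endomorphism and a compact operator. It must vanish at
every non-isolated point, since each neighbourhood of such a point contains infinitely
many disjoint nonempty open sets. At an isolated point all the $\sigma(b)$ vanish. It
follows that $\cZ$ commutes with $\cD^0$ (compare \cite[Remark 5.12]{Co13}).

Fix a non-isolated point $x$. The space $S_x$ is the orthogonal sum of the joint
eigenspaces of $\cZ$, and each of these is invariant under $\cD^0$. Fix one of them, $N$, and
write $z_N$ for the eigenvalue of $z\in\cZ$ on $N$. The form $g_N(a,b)=g(a,b)_N$ on real
elements of $\cA$ is positive semidefinite. By \eqref{formD} it depends only on the numbers
$\theta_ja(x)$ and $\theta_jb(x)$, so it has finite rank $r$. Choose real $a_1,\dots,a_r$ with
$a_j(x)=0$ and $g_N(a_j,a_k)=\delta_{jk}$. This family is free at $x$. If $b$ is real and
$g_N(b,b)=0$, then the self-adjoint operator $\sigma(b)$ vanishes on $N$. Therefore
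\begin{equation}\label{sigmaN}
\sigma(b)=\sum_jg_N(a_j,b)\,\sigma(a_j)\quad\text{on }N,\qquad\forall b\in\cA .
\end{equation}

\begin{prop}\label{isolated}
The point $x$ is isolated in $F=\{a_1=\dots=a_r=0\}$.
\end{prop}

The proof takes up the next three lemmas. For $v\in S_x$ define $\nu_v\in\cH_{-s_0}$ by
$\langle\nu_v,w\rangle=\langle v,w(x)\rangle$. Put $\cN=\{\nu_v:v\in N\}$, and let $\cM^m$ be the linear
span of $\cD^m\cN$. Then $\cM^0=\cN$, and $\cM^m=0$ for $m<0$. Since $\cZ\subset\cS^0$,
\begin{equation}\label{lower}
(z-z_N)\cM^m\subset\cM^{m-1}\qquad\forall z\in\cZ .
\end{equation}
Put $W_j=\nabla a_j$, $\sigma_j=\sigma(a_j)$ and $\cE=\frac14\sum a_jW_j$. In the model $D^2=-\Delta$ on
$\R^r$, the operator $W_j$ is $-2\,\partial/\partial y_j$.

\begin{lem}\label{module}
{\rm(a)} The operator $D^2+\frac14\sum W_j^2$ maps $\cM^m$ into $\cM^{m+1}$.

{\rm(b)} The operator $\cE$ preserves $\cM^m$. On $\cM^m/\cM^{m-1}$ it is diagonalizable, with
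eigenvalues among the numbers $(r+k)/2$, $0\leq k\leq m$.
\end{lem}

\proof (a) Put $D^\perp=D-\frac i2\sum\sigma_jW_j$. For $b\in\cA$,
\[
[D^\perp,b]=-i\sigma(b)+i\sum\sigma_j\,g(a_j,b),
\]
and this vanishes on $N$ by \eqref{sigmaN}. So for $\nu\in\cN$ the vector $\mu=D^\perp\nu$ satisfies
$b\mu=b(x)\mu$ for all $b$. Writing $w=\sum w_k\eta_k$, we see that $\langle\mu,w\rangle$ depends only on
$w(x)$. Thus $\mu=\nu_{v'}$ for some $v'\in S_x$. For $z\in\cZ$ we have
$(z-z_N)\mu=[z,D^\perp]\nu\in\cN$, because $[z,D]$ and $[z,W_j]$ lie in $\cD^0$ and $z$ commutes with
$\sigma_j$. Hence $(z-z_N)^2v'=0$ for all $z$, and $v'\in N$. Since $[\sigma_j,W_j]\in\cD^0$, we obtain
\[
D\nu\equiv\tfrac i2\sum W_j\sigma_j\nu\pmod{\cN}.
\]
Apply this twice, and use that $[D,W_j]$ and $[W_j,W_k]$ lie in $\cD^1$. We get
\[
D^2\nu\equiv-\tfrac14\sum W_jW_k\sigma_k\sigma_j\nu\equiv-\tfrac14\sum W_j^2\nu\pmod{\cM^1}.
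\]
This is (a) for $m=0$. The general case follows because $D^2+\frac14\sum W_j^2\in\cS^2$.

(b) On $\bigoplus_m\cM^m/\cM^{m-1}$, the $a_j$ induce commuting maps of degree $-1$, by
\eqref{lower}. The $Y_j=W_j/2$ induce commuting maps of degree $1$, and
$[a_j,Y_k]=\delta_{jk}$, again by \eqref{lower}. So $\cE=\frac12(r+E)$ with $E=\sum Y_ja_j$. These
commutation relations imply
\[
E(E-1)\cdots(E-m)=\sum_{|\alpha|=m+1}\frac{(m+1)!}{\alpha!}\,Y^\alpha a^\alpha ,
\]
and the right side vanishes in degree $m$.
\endproof

For $\mu\in\cM^m$ and $0<t\leq1$, let $h_\mu(t)$ be the restriction of $e^{-tD^2}\mu\in\cH_\infty$
to $F$. Estimates on $h_\mu$ refer to the uniform norm on $F$, as $t\to0$.

\begin{lem}\label{limit}
For $\nu\in\cN$ there is a continuous section $q$ of $S$ over $F$, vanishing on
$F\setminus\{x\}$, such that $t^{r/2}h_\nu(t)=q+O(t^{1/4})$.
\end{lem}

\proof Call $\beta$ admissible if $h_\mu(t)=O(t^{-(\beta+m)/2})$ for all $m$ and all $\mu\in\cM^m$.
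Every $\beta>2s_0$ is admissible, by Lemma \ref{basic}(a).

Let $\beta$ be admissible, $\mu\in\cM^m$ and $b\in\cA$. Taylor's formula for the function
$u\mapsto e^{-(t-u)D^2}be^{-uD^2}\mu$ reads
\[
be^{-tD^2}\mu=\sum_{k<K}\frac{t^k}{k!}e^{-tD^2}(\nabla^kb)\mu
+\int_0^t\frac{(t-u)^{K-1}}{(K-1)!}e^{-(t-u)D^2}(\nabla^Kb)e^{-uD^2}\mu\,du .
\]
Here $\nabla^Kb\in\op^K$, $\mu\in\cH_{-s_0-m-1}$, and one of $u$, $t-u$ is at least $t/2$. So the
integral is $O(t^{(K-2s_0-m-1)/2})$ in $\cH_{s_0}$, which is negligible for large $K$. On $F$, the
$k$-th term of the sum is $O(t^{-(\beta+m-k)/2})$. Hence
\begin{equation}\label{expand}
b\,h_\mu=h_{b\mu}+t\,h_{(\nabla b)\mu}+O(t^{-(\beta+m-2)/2}).
\end{equation}
Apply this to $b=a_j$, with $W_j\mu$ in place of $\mu$. The left side is zero, since $a_j$
vanishes on $F$. Summing over $j$, we find
$\frac t4\sum h_{W_j^2\mu}=-h_{\cE\mu}+O(t^{-(\beta+m-1)/2})$. But $\dot h_\mu=-h_{D^2\mu}$, so Lemma
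\ref{module}(a) gives
\begin{equation}\label{ode}
t\,\dot h_\mu=-h_{\cE\mu}+O(t^{-(\beta+m-1)/2}).
\end{equation}

Now let $\beta'>\max(r,\beta-1)$. If $\cE\mu\equiv\frac{r+k}2\mu$ modulo $\cM^{m-1}$, with $k\leq m$, then
\eqref{ode} yields
\[
\frac d{dt}\big(t^{(r+k)/2}h_\mu\big)=O\big(t^{-1+(r+k-\beta'-m)/2}\big).
\]
The exponent is less than $-1$, so integrating from $t$ to $1$ gives
$h_\mu=O(t^{-(\beta'+m)/2})$. By Lemma \ref{module}(b) such $\mu$ span $\cM^m$. Thus $\beta'$ is admissible.
By iteration, every $\beta>r$ is admissible.

Take $\beta=r+\frac12$ and $\mu=\nu$. Since $\cE\nu=\frac r2\nu$, equation \eqref{ode} becomes
$\frac d{dt}(t^{r/2}h_\nu)=O(t^{-3/4})$. This proves the uniform convergence to a continuous
section $q$, at the stated rate. If $b(x)=0$, then $b\nu=0$, and \eqref{expand} gives
$t^{r/2}b\,h_\nu=O(t^{1/4})$. So $bq=0$ for all such $b$, and $q$ vanishes off $x$.
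\endproof

\begin{lem}\label{nonzero}
If $\nu=\nu_v\neq0$, then $q(x)\neq0$.
\end{lem}

\proof Suppose that $q(x)=0$. Then
\[
\langle\nu,e^{-tD^2}\nu\rangle=\langle v,h_\nu(t)(x)\rangle=O(t^{-r/2+1/4}).
\]
The left side is positive and increases as $t$ decreases, so $r\geq1$. Put
$s=\frac r2-\frac18>0$. Integrating against $t^{s-1}dt$ over $(0,1]$ shows that $\nu\in\cH_{-s}$.

Choose $w\in\cH_\infty$ with $w(x)=v$, supported in a set $O$ on which \eqref{dual} holds.
Choose $\psi\in C_c^\infty(\R^r)$ with $\psi(0)=1$, and put $w_\epsilon=\psi(a/\epsilon)w$. By Lemma
\ref{fibre}(a), the support of $w_\epsilon$ has measure $O(\epsilon^r)$. So \eqref{chain} gives
$\|w_\epsilon\|_k=O(\epsilon^{r/2-k})$ for integers $k\geq0$, and by interpolation for all real
$k\geq0$. Hence
$|v|^2=\langle\nu,w_\epsilon\rangle\leq\|\nu\|_{-s}\|w_\epsilon\|_s=O(\epsilon^{1/8})$, a contradiction.
\endproof

We have found a continuous section over $F$ which is nonzero exactly at $x$. This proves
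Proposition \ref{isolated}.

\begin{cor}\label{allsheets}
For every joint eigenspace $N\subset S_x$, the form $g_N$ has rank $\dim T_x$, and so defines a
Euclidean metric on the dual of $T_x$.
\end{cor}

\proof If $r<\dim T_x$, we can enlarge $a$ to a family $(a,b)$ free at $x$. By Lemma
\ref{fibre}(c) this family is an open map near $x$. Then $x$ is not isolated in $F$, a
contradiction.
\endproof

\section{Transport of fibres}\label{transport}

We keep $x$, $a$ and $F$ as in \S\ref{heat}.

\begin{prop}\label{injreg}
The map $a$ is injective near $x$.
\end{prop}

\proof We first lift the coordinate translations to $\cH_\infty$. By Corollary
\ref{allsheets}, the matrix $(g(a_j,a_k))$, whose entries lie in the commutative algebra $\cZ$,
has a determinant $z$ which is invertible on the whole of $S_x$. The Cayley--Hamilton theorem for
$z+1-e\in M_n(\cA)$ shows that, near $x$, the inverse of $z$ is a polynomial in $z$ with real
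coefficients in $\cA$. So there are self-adjoint $G_{jk}\in\cZ$ with
$\sum_kG_{jk}\,g(a_k,a_l)=\delta_{jl}$ on an open set $O\ni x$. We may assume that \eqref{dual} holds on
$O$. Put
\[
V_j=-\tfrac14\sum_k(G_{jk}W_k+W_kG_{jk})\in\OP^1 .
\]
This operator is skew-symmetric, its commutators with $\cA$ are endomorphisms, and
$[V_j,a_l]=\delta_{jl}$ on $O$.

For every $w\in\cH_\infty$, the equation $\dot w_t=V_jw_t$, $w_0=w$, has a solution in $\cH_\infty$.
To see this, let $\Pi$ be the spectral projection of $|D|$ for $[0,R]$. Since
$[\Lambda^{2k},V_j]\in\op^{2k}$, the curves $\exp(t\Pi V_j\Pi)\Pi w$ have $\cH_{2k}$-norm at most
$e^{C_k|t|}\|w\|_{2k}$, uniformly in $R$. Ascoli's theorem gives a solution as $R\to\infty$. It is
unique by skew-symmetry, so it defines a linear map $e^{tV_j}$ of $\cH_\infty$.

By Proposition \ref{isolated} there is an open set $O'\ni x$, with closure in $O$, such that
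$F\cap\overline{O'}=\{x\}$ and the rank of $S$ is constant on $O'$. Let $Q$ be an open cube centred at
$0$ whose closure does not meet $a(\partial O')$. The set $K=O'\cap a^{-1}(\overline Q)$ is compact. Take
$\chi\in\cA_c(O')$ equal to $1$ near $K$. For $y\in Q$ and $w\in\cH_\infty$, put
\[
m_w(y)=\rho_{\chi(w|w)}(y)=\int_{O'}(w|w)\,d\lambda_y .
\]
If $G\in C_c^\infty(Q)$, then $[V_j,\chi G(a)]=\chi\,(\partial G/\partial y_j)(a)$, because $G(a)$ vanishes on
the support of $[V_j,\chi]$. With $w_t=e^{tV_j}w$, we therefore have
\[
\frac d{dt}\int G\,m_{w_t}\,dy=\langle w_t,[\chi G(a),V_j]w_t\rangle
=-\int\frac{\partial G}{\partial y_j}\,m_{w_t}\,dy .
\]
This is a transport equation. It gives $m_{w_t}(y)=m_w(y+t\mathbf e_j)$ whenever both points lie in
$Q$, where $\mathbf e_j$ is the $j$-th basis vector. Putting $U(y)=e^{y_1V_1}\cdots e^{y_rV_r}$, we obtain
\[
m_w(y)=m_{U(y)w}(0)=\lambda_0(\{x\})\,|(U(y)w)(x)|^2\qquad\forall y\in Q .
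\]
So the hermitian form $w\mapsto m_w(y)$ has rank at most $\dim S_x$. By Lemma \ref{fibre}(b), its null
space consists of the sections vanishing on $O'\cap a^{-1}(y)$. If this set had two points, the rank
would be at least $2\dim S_x$. Hence $a$ is injective on $O'\cap a^{-1}(Q)$.
\endproof

\section{Reconstruction Theorem}\label{recon}

\begin{proof}[Proof of Theorem \ref{mainreg}]
At an isolated point the empty family satisfies the hypothesis of Lemma \ref{criterion}. At any
other point, Proposition \ref{injreg} provides a family which does. So that lemma applies. Every
smooth real vector field has a divergence, so $T_x$ is the tangent space. By Corollary
\ref{allsheets}, on each joint eigenspace $N$ we have $\sigma(b)^2=g_N(b,b)$ for a Euclidean metric
$g_N$. This describes the symbol and shows that $D$ is elliptic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first (3). By Theorem \ref{mainreg}, only the dimension remains to be found. A component has
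dimension $r\leq p$ by Lemma \ref{rank}. If $r<p$, then $\Lambda^{-p}$ is of trace class on this
component, by ellipticity. The component then has measure zero by (5), which is impossible.

Assume now (4). By Proposition \ref{injor}, Lemma \ref{criterion} applies, with charts of dimension
$p$. It remains to prove orientation and ellipticity.

Consider the form $\varpi=\sum a^0da^1\wedge\dots\wedge da^p$ attached to $c$. In a chart, write
$\varpi=u\,dy_1\wedge\dots\wedge dy_p$. By Lemma \ref{antisym},
\[
\pi_D(c)=\frac{(-i)^p}{p!}\,u\,\Gamma,\qquad
\Gamma=\sum_{\pi\in\mathfrak S_p}\operatorname{sgn}(\pi)\,\sigma(y_{\pi(1)})\cdots\sigma(y_{\pi(p)}).
\]
Here $\Gamma^*=(-1)^{p(p-1)/2}\Gamma$, and $\pi_D(c)$ is self-adjoint and invertible. So
$i^{p(p+1)/2}\varpi$ is real and nowhere zero, and it orients $X$.

Suppose that $D$ is not elliptic. Then there are a chart and a smooth section $v$ such that, at
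$y=0$, we have $v\neq0$ and $\sigma(y_1)v=0$. Fix $\psi\in C_c^\infty(\R^p)$ equal to $1$ on $[0,1]^p$. For
small $\epsilon$ and $R\geq1/\epsilon$, consider the sections
\[
w=\psi(y/\epsilon)\,\phi(y)\,v(y),
\]
where $\phi$ is a trigonometric polynomial of period $\epsilon$ in each variable, with frequencies
$|k_1|\leq R/\epsilon$ and $|k_j|\leq R$ for $j>1$. They form a space of dimension at least
$c_0\epsilon^{p-1}R^p$. Since $\sigma(y_1)v=O(\epsilon)$ on their support, they satisfy
$\|\Lambda w\|\leq CR\|w\|$. The constants $c_0>0$ and $C$ do not depend on $\epsilon$ or $R$.

Choose a real $f\in\cA$ equal to $1$ on the support of $\psi(y/\epsilon)$, with
$\int f^2d\lambda=O(\epsilon^p)$. Jensen's inequality gives
$\langle w,f\Lambda^{-p}fw\rangle\geq(CR)^{-p}\|w\|^2$. By the min-max principle,
$\mu_k(f\Lambda^{-p}f)\geq c_1\epsilon^{p-1}/k$ for all large $k$, with $c_1>0$ independent of $\epsilon$. Then (5)
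gives
\[
c_1\epsilon^{p-1}\leq\Tr_\omega(f\Lambda^{-p}f)=\int f^2\,d\lambda=O(\epsilon^p),
\]
which is false for small $\epsilon$.
\end{proof}

\begin{cor}
A commutative unital involutive algebra is isomorphic to $C^\infty(X)$, for a compact
$p$-dimensional manifold $X$ without boundary, if and only if it acts faithfully in a triple
satisfying {\rm(1)}, {\rm(2)}, {\rm(3)} and {\rm(5)}.
\end{cor}

\proof One direction is Theorem \ref{main}. For the other, choose a Riemannian metric and take a
constant multiple of $d+d^*$ on complex differential forms. Conditions (1)--(3) are checked as in
the proof of \cite[Theorem 11.4]{Co13}, and (5) follows from the trace theorem \cite{Co88}. No
orientation is used.
\endproof

\section{A singular example}\label{example}

We prove Theorem \ref{counter}. The example is a metric horn, with an extra circle which expands so
as to keep the volume density constant.

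Let $\T=\R/2\pi\Z$ and $M=\T^8\times\T\times\T$, with coordinates $(x,y,z)$ and Haar measure. Let
$\Sigma=\{x=0\}$. Choose $h\in C^\infty(\T^8)$ equal to $|x|^2$ near $0$ and positive elsewhere. Let $\cA$ be
the algebra of smooth functions $f$ on $M$ such that $\partial_yf$ vanishes to infinite order on
$\Sigma$. It acts on $\cH=L^2(M,\C^{32})$.

The space $X$ is obtained from $M$ by collapsing each $y$-circle in $\Sigma$ to a point. Near such a
point, $X$ is the product of $\R$ with the cone over $S^7\times S^1$. Its local homology there is nonzero
in degrees $3$, $9$ and $10$. So $X$ is not a topological manifold.

Let $\gamma_1,\dots,\gamma_{10}\in M_{32}(\C)$ be anticommuting self-adjoint unitaries. Put
\[
D=D_x-i\,h^{-1}\gamma_9\,\partial_y-i\,h\,\gamma_{10}\,\partial_z,\qquad
D_x=-i\sum_{j\leq8}\gamma_j\,\partial_{x_j}.
\]
This operator is symmetric on $\cA^{32}$, preserves that space, and satisfies (2). We denote its
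closure by $D$ as well.

\begin{lem}
The operator $D$ is self-adjoint, and $\cH_\infty=\cA^{32}$.
\end{lem}

\proof On the Fourier mode $e^{i(ky+lz)}$ we have $D=D_x+B$, with $B=kh^{-1}\gamma_9+lh\gamma_{10}$. Then
$D^2=-\Delta_x+k^2h^{-2}+l^2h^2+(D_xB+BD_x)$. The last term is a matrix of norm at most
\[
\frac{|dh|}h\big(|k|h^{-1}+|l|h\big)\leq\tfrac12(k^2h^{-2}+l^2h^2)+4h^{-1}+C .
\]
The constant in Hardy's inequality on $\R^8$ is $9$. After localization this gives
$\|h^{-1/2}w\|^2\leq\frac18\|d_xw\|^2+C\|w\|^2$. Therefore, on $\cA^{32}$,
\begin{equation}\label{coercive}
\|d_xw\|^2+\|h^{-1}\partial_yw\|^2+\|h\,\partial_zw\|^2\leq2\|Dw\|^2+C\|w\|^2 .
\end{equation}

On a mode with $k=0$, the operator is elliptic on $\T^8$, and so is essentially self-adjoint. Let
$k\neq0$, and let $w$ lie in the maximal domain over $\T^8\setminus\{0\}$. Then $w$ is locally in $H^1$
there. Let $\chi_\epsilon$ be a cutoff vanishing for $|x|\leq\epsilon$ and equal to $1$ for $|x|\geq2\epsilon$, with
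$|d\chi_\epsilon|\leq Ch^{-1/2}$. Apply \eqref{coercive} to $\chi_\epsilon h^{-s}w$ and let $\epsilon\to0$. We get,
uniformly in $k\neq0$ and $l$,
\begin{equation}\label{weight}
\|h^{-s-1}w\|\leq C_s\big(\|h^{-s}Dw\|+\|h^{-s-1/2}w\|\big).
\end{equation}
The case $s=-\frac12$ shows that $h^{-1/2}w\in L^2$. So $\chi_\epsilon w\to w$ in the graph norm, and the minimal
and maximal domains agree. Hence $D$ is self-adjoint, and $\cA^{32}\subset\cH_\infty$.

Since $|l|^{2/3}\leq h^{-1}+l^2h^2$, Hardy's inequality and \eqref{coercive} give
$k^2+|l|^{2/3}\leq C\Lambda^2$ on each mode. So $\partial_y$ and $\partial_z$ preserve $\cH_\infty$. Split $\cH_\infty$
into the part independent of $y$ and the part with zero $y$-average. On the first part, the equation
$D_xw=Dw-Bw$ and the ellipticity of $D_x$ give all $x$-derivatives, by induction. So its elements are
smooth. On the second part, induction on \eqref{weight} shows that $h^{-s}w\in L^2$ for all $s$. The
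same elliptic induction, applied to all the $h^{-s}w$ at once, shows that $w$ is smooth. It then
vanishes to infinite order on $\Sigma$.
\endproof

\begin{lem}
Condition {\rm(1)} holds with $p=10$, and $f\mapsto\Tr_\omega(f\Lambda^{-10})$ is a positive multiple of the
integral against Haar measure.
\end{lem}

\proof We use the Cwikel--Lieb--Rozenblum inequality on $\T^8$ (see \cite{LS}): the operator
$1-\Delta_x-W$ has at most $C\int W_+^4\,dx$ negative eigenvalues. Let $\chi=\chi(x)$ be smooth, with
$0\leq\chi\leq1$, and put $I(\chi)=\int_{\supp\chi}(1+h^{-1})\,dx<\infty$. By \eqref{coercive} and the min-max
principle, for $R\geq1$ the number of singular values of $\chi\Lambda^{-1}$ exceeding $C/R$ is at most a
constant times
\[
\sum_{k,l}\int\big(R^2\chi^2-k^2h^{-2}-l^2h^2\big)_+^4\,dx
\leq R^8\int_{\supp\chi}(1+2Rh)\Big(1+\frac{2R}h\Big)dx\leq C'I(\chi)R^{10}.
\]
Thus $\mu_j(\chi\Lambda^{-1})\leq C(I(\chi)/j)^{1/10}$. Taking $\chi=1$ gives (1). It follows that
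$\Tr_\omega(\chi\Lambda^{-10})\leq C\,I(\chi)^{1/10}$, which tends to $0$ as the support of $\chi$ shrinks to $0$. So
the Dixmier measure gives no mass to the image of $\Sigma$.

Off $\Sigma$, the operator $D$ is of Dirac type for the metric $dx^2+h^2dy^2+h^{-2}dz^2$, whose volume is
Haar measure. If $f$ is smooth and supported off $\Sigma$, a local parametrix for $(1+D^2)^5$ shows that
$\Lambda^{-10}f$ is a classical pseudodifferential operator of order $-10$, up to an operator of trace class.
The trace theorem \cite{Co88} says that its Dixmier trace is a universal constant times the integral
of the trace of its principal symbol over the cosphere bundle. This is a fixed positive multiple of
$\int f$.
\endproof

After multiplying $D$ by a constant, (5) holds with $e=1\in M_{32}(\cA)$. This proves Theorem
\ref{counter}. By Theorem \ref{main}, this triple is neither regular nor orientable.

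\section{Final remarks}\label{final}

\subsection{Strong regularity}
Theorem \ref{main} covers triples to which the earlier results do not apply, even when all five
conditions hold. Take the direct sum of the Dirac operators of two different flat metrics on $\T^2$ with
the same volume form. It satisfies (1)--(5), but $[D,a]^2$ is not always in $\cA$. By
\cite[Remark 5.12]{Co13} it is not strongly regular. So the direct sum in the description of the
symbol in Theorem \ref{mainreg} cannot be avoided.

\subsection{The spin$^c$ case}
Antisymmetric chains over a commutative algebra are cycles. Lemma \ref{antisym} therefore removes the
antisymmetry hypothesis from \cite[Theorem 1.2]{Co13} as well.

\subsection{The hypotheses of Theorem \ref{mainreg}}
Regularity is needed, by Theorem \ref{counter}. For the other two hypotheses, let $\cA$ be the algebra of
even smooth functions on the circle, so that $X$ is an interval. The operator $\sqrt{-\Delta}$ on even
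functions satisfies (3) and (5$'$), but not (2). The operator $d+d^*$ on forms invariant under
$t\mapsto-t$ satisfies (2) and (3), and $\cH_\infty$ is free on $1$ and $\sin t\,dt$. Only the hermitian
structure fails, as it degenerates at the end points.

We have not determined whether finitely many powers of $\delta$ would suffice in Theorem \ref{mainreg}.

\appendix
\section{Regularity}

We prove Lemma \ref{calc}. Let $\Pi_0$ be the spectral projection of $|D|$ for $[0,2)$, and $\Pi_j$ that for
$[2^j,2^{j+1})$, $j\geq1$. Every element of $\cD$ lies in $\OP^M$ for some $M$. We use the following test:
if $T\in\op^M$ and
\begin{equation}\label{test}
\|T\Pi_j\|=O(2^{j(m+\epsilon)})\qquad\forall\epsilon>0,
\end{equation}
then $T\in\op^{m+\epsilon}$ for all $\epsilon>0$. Indeed, summing over $j$ shows that $T$ is bounded from
$\cH_{m+\epsilon}$ to $\cH$. Interpolate this with the bound from $\cH_{s'+M}$ to $\cH_{s'}$. For a fixed
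target $\cH_s$, the additional loss is $(s/s')(M-m-\epsilon)$, which tends to $0$ as $s'\to\pm\infty$.

Let $T\in\cD^m\cap\OP^M$. The Landau--Kolmogorov inequality, applied to the function
$t\mapsto e^{it|D|}T\Pi_je^{-it|D|}$, gives for $k<K$
\[
\|\delta^k(T)\Pi_j\|\leq C_K\,\|T\Pi_j\|^{1-k/K}\,\|\delta^K(T)\Pi_j\|^{k/K}.
\]
Since $\|\delta^K(T)\Pi_j\|=O(2^{jM})$ and $K$ is arbitrary, $\delta^k(T)$ satisfies \eqref{test}. Hence
$\nabla T=2\delta(T)|D|+\delta^2(T)$ belongs to $\cD^{m+1}$.

Next let $T\in\cD^m$ with $m\geq0$, and let $b\in\cA$ be real. By (2), some power of the derivation
$[b,\cdot\,]$ annihilates $T$. So $e^{-itb}Te^{itb}$ is a polynomial in $t$. Let $\tau\geq1$, and let $w$ lie in
the spectral subspace $|D|\leq2\tau$. We have $e^{-itb}De^{itb}=D+t\sigma(b)$ and $\sigma(b)\in\op^0$. Therefore
\[
\|e^{itb}w\|_s\leq C_s\,\tau^s\|w\|\qquad\text{for }|t|\leq\tau ,
\]
first for integers $s\geq0$, and then for all $s\geq0$ by interpolation. The polynomial
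$t\mapsto e^{-itb}Te^{itb}w$, whose degree is bounded independently of $w$, is thus bounded by
$C\tau^{m+\epsilon}\|w\|$ on $[-\tau,\tau]$. Estimating its derivative at $0$, we obtain
\[
\|[T,b]w\|\leq C'\tau^{m-1+\epsilon}\|w\| .
\]
Taking $\tau=2^j$ and using \eqref{test} gives $[T,b]\in\cD^{m-1}$. If $m=0$, we may instead let $\tau\to\infty$
with $w$ fixed, and we find $[T,b]=0$. So $\cD^0$ consists of endomorphisms. This also settles the case
$m<0$, since then $\cD^m\subset\cD^0$. \qed

\end{document}
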